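# The Chern numbers of Hilbert schemes of K3 surfaces and of generalised Kummer varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give closed formulas for all Chern numbers of Beauville's two series of hyperkähler manifolds, in every dimension. For Hilbert schemes of K3 surfaces this proves a conjecture of Oberdieck. We show that their Chern character numbers have the sign predicted by Oberdieck, Song and Voisin, and we prove positivity for a family of monomial Chern numbers. The cobordism classes of the two series determine each other through a single differential equation of Chazy type. These results follow from identifying the two series with the genus 0 and genus 1 parts of a twisted Gromov–Witten theory of $\mathbb P^1$.

## 1. Introduction

Let $K3^{[n]}$ be the Hilbert scheme of $n$ points on a K3 surface, and let $\mathrm{Kum}_n$ be the generalised Kummer variety. Both have dimension $2n$.

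### Previous work

Ellingsrud, Göttsche and Lehn [EGL] and Nieper-Wißkirchen [N1] showed how to compute the Chern numbers of these manifolds by localisation, one dimension at a time. Formulas valid for all $n$ are known for special genera, such as the $\chi_y$-genus [GS] and the elliptic genus [BL, N2]. Oberdieck, Song and Voisin [OSV] computed $\int \mathrm{ch}_{2n}$ for both series and $\int\mathrm{ch}_{2k}\mathrm{ch}_{2n-2k}$ for $\mathrm{Kum}_n$. Oberdieck [Ob] conjectured a formula for all Chern character numbers of $K3^{[n]}$. The recent preprint [HC] treats odd Chern characters on Hilbert schemes of surfaces and leaves the general even case open.

There are two open questions about signs on an irreducible compact hyperkähler manifold of dimension $2n$.

* Are all monomial Chern numbers positive [N1]?
* Is $(-1)^n\int \mathrm{ch}_{2k_1}\cdots\mathrm{ch}_{2k_r}$ always positive [OSV]? This was proved in [OSV] for $\mathrm{Kum}_n$, but not for $K3^{[n]}$.

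### Results

For a compact complex manifold $X$ put
$$p_k=(-1)^k\frac{(2k)!}{2}\,\mathrm{ch}_{2k}(T_X),\qquad \phi(X)=\int_X\exp\Big(\sum_{k\ge1}t_kp_k\Big)\in\mathbb Q[t_1,t_2,\dots].$$
If $X$ is holomorphic symplectic, then
$$c(T_X)=\exp\sum_{k\ge1}(-1)^{k-1}p_k/k. \tag{1}$$
In that case $p_1=c_2$, $p_2=c_2^2-2c_4$, and $\phi(X)$ records all Chern numbers of $X$.

Let $v$ be the column vector with entries $v_k=z^k/k!^2$, for $k\ge0$. Define matrices indexed by $k,l\geq 0$ by
$$A_{kl}=\frac{k^2}{k+l}v_kv_l,\qquad B_{kl}=\frac{kl}{k+l}v_kv_l,\qquad C_{kl}=(2k+2l)!\,t_{k+l},$$
with $A_{00}=B_{00}=C_{00}=0$. Put
$$\Delta_+=\det(1+BC),\qquad \Delta_-=\det(1-AC),\qquad W=v^{\mathsf T}C(1+BC)^{-1}v.$$
Here $\det=\exp\operatorname{tr}\log$, and all sums converge $z$-adically.

**Theorem 1 (closed formulas).** *For all $n\ge0$,*
$$\phi(K3^{[n]})=[z^n]\ \frac{e^{(n-1)W}}{(\Delta_+\Delta_-)^{12}},\qquad\quad \phi(\mathrm{Kum}_n)=(n+1)\,[z^n]\ e^{(n+1)W}\,\frac{\Delta_+^2}{\Delta_-^2}.$$

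The first formula is equivalent to Conjecture A of [Ob]; we match the notation in §4.

For example, setting $t_1=1$ and all other $t_k=0$ gives $W=4z-2z^2$, $\Delta_+=1$ and $\Delta_-=1-2z$. Hence
$$\int_{K3^{[n]}}c_2^n=n!\,[z^n]\frac{e^{(n-1)(4z-2z^2)}}{(1-2z)^{12}},\qquad \int_{\mathrm{Kum}_n}c_2^n=(n+1)!\,[z^n]\frac{e^{(n+1)(4z-2z^2)}}{(1-2z)^{2}}.$$
These sequences begin $24,\,828,\,36800$ and $24,\,756,\,30208,\,1470000$, in agreement with the tables in [EGL] and [N1].

**Theorem 2 (positivity).** *Let $X$ be a deformation of $K3^{[n]}$ or $\mathrm{Kum}_n$, with $n\geq1$.*

*(a) For every partition $n=k_1+\dots+k_r$ we have $(-1)^n\int_X\mathrm{ch}_{2k_1}\cdots\mathrm{ch}_{2k_r}>0$.*

*(b) More generally, let $j,b,r,l\ge0$ be arbitrary. Then*
$$\int_X c_{2j}\;c_4^{\,b}\;p_{k_1}\cdots p_{k_r}\;c_{2m_1}\cdots c_{2m_l}>0$$
*whenever the integrand has top degree and $30\sum m_i^2\le n$. In particular, all Chern numbers $c_2^ac_4^bc_{2j}$ are positive.*

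For O'Grady's two examples, (a) is a finite check using their known Chern numbers (see [BS]). So the second question has a positive answer for every known hyperkähler manifold. Part (b) answers the first question only in part: we do not prove positivity of every monomial, even for the two series.

Write $D=q\,d/dq$, and denote $D$ also by a prime. On series without constant term, $D^{-1}$ sends $q^a$ to $q^a/a$.

**Theorem 3 (a Chazy equation in cobordism).** *With coefficients in the rational complex cobordism ring, put*
$$Y=\sum_{n\ge1}[\mathrm{Kum}_{n-1}]\frac{q^n}{n},\qquad H=\sum_{n\ge0}[K3^{[n]}]\,q^n,\qquad P=1-\frac{H'}{H}.$$
*Then*
$$Y''-PY'+2P'Y=0 .$$

Comparing coefficients determines each series from the other. For instance, $[\mathrm{Kum}_2]=3[K3^{[2]}]-\frac32[K3]^2$. On taking Euler characteristics, $P$ becomes the Eisenstein series $E_2$ and $Y$ becomes $-E_2''/24$. The equation is then the derivative of Chazy's equation $E_2'''=E_2E_2''-\frac32E_2'^2$.

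All three theorems come from a correspondence with stable maps. On $\overline M_{g,m}(\mathbb P^1,d)$ let $\pi$ be the universal curve and $f$ the universal map. With $\beta_{2k}$ the Bernoulli numbers, put
$$\mathbb V=R\pi_*f^*\big([\mathcal O(1)]-[\mathcal O]\big),\qquad \mathsf p_k=\frac{(2k)!^2}{\beta_{2k}}\,\mathrm{ch}_{2k}(\mathbb V),\qquad \Theta=\exp\sum_{k\ge1}t_k\mathsf p_k .$$

**Theorem 4 (correspondence).** *We have*
$$\phi(\mathrm{Kum}_{d-1})=d^4\int_{\overline M_{0,0}(\mathbb P^1,d)}\Theta,\qquad \sum_{n\ge0}\phi(K3^{[n]})q^n=\exp\Big(24\sum_{d\ge1}q^d\int_{[\overline M_{1,0}(\mathbb P^1,d)]^{\rm vir}}\Theta\Big).$$

Links between sums over partitions, Hilbert schemes of the plane and stationary Gromov–Witten theory go back to [OP, LQW, NO]. The point here is that characteristic classes of the *tangent bundle* become a twisting which preserves the Gromov–Witten axioms. Relations on moduli spaces of curves then constrain Chern numbers.

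**Notation.** From now on $Y$ and $H$ denote their images under $\phi$. This loses no information, since all odd Chern classes involved vanish rationally. Put
$$F=\sum_{n\ge1}\phi(\mathrm{Kum}_{n-1})\frac{q^n}{n^4},\qquad S=F',\qquad G=\log H,\qquad \Lambda=G-\log q,\qquad \partial_k=\frac{\partial}{\partial t_k}.$$
Thus $Y=S''=q+O(q^2)$ and $P=-\Lambda'$.

## 2. A sum over partitions

Let $h(\square)$ denote the hook length of a box of a partition $\lambda$, and set
$$Z=\sum_\lambda q^{|\lambda|}\prod_{\square\in\lambda}\frac{\exp\sum_kt_k(\hbar h(\square))^{2k}}{(\hbar h(\square))^2}.$$

**Proposition 5.** $\log Z=\hbar^{-2}F+\frac1{24}G+O(\hbar^2)$.

*Proof.* A line bundle $L$ on a smooth projective surface $\Sigma$ induces a line bundle $L_n$ on $\Sigma^{[n]}$, pulled back from the symmetric product. Put
$$H_{\Sigma,L}=\sum_nq^n\int_{\Sigma^{[n]}}\exp\Big(c_1(L_n)+\sum t_kp_k\Big).$$
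By [EGL, Theorem 4.2], in the form of [N1, Proposition 3], $\log H_{\Sigma,L}$ is a universal linear combination of $L^2$, $Lc_1$, $c_1^2$ and $c_2$.

The tangent weights of the Hilbert scheme of $\mathbb C^2$ at $\lambda$ are $(a+1)\epsilon_1-l\epsilon_2$ and $(l+1)\epsilon_2-a\epsilon_1$. Here $(a,l)$ runs over the arm and leg lengths of the boxes. Define
$$Z(q;\epsilon_1,\epsilon_2)=\sum_\lambda q^{|\lambda|}\prod_{\text{weights }\nu}\nu^{-1}\exp\Big(\tfrac12\sum_k(-1)^kt_k\nu^{2k}\Big),\qquad \ell_n=[q^n]\log Z(q;\epsilon_1,\epsilon_2).$$
Then $Z=Z(q;i\hbar,-i\hbar)$. Each $\ell_n$ is symmetric in $\epsilon_1,\epsilon_2$ and is unchanged when both change sign.

For a toric pair $(\Sigma,L)$, localisation expresses the equivariant version of $[q^n]\log H_{\Sigma,L}$ as a sum over the fixed points of $\Sigma$:
$$\sum_{x}e^{nL_x}\,\ell_n(\epsilon_1(x),\epsilon_2(x)). \tag{2}$$
This sum is therefore regular, meaning that its $t$-coefficients are power series in the equivariant parameters.

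In the spirit of [GM], apply this to $\mathbb P^1\times\mathbb P^1$ with $L=\mathcal O$ and with $L=-K$. Writing $\bar\ell_n=\ell_n(\epsilon_1,-\epsilon_2)$, we find that
$$\ell_n+\bar\ell_n\qquad\text{and}\qquad \cosh(n\epsilon_1+n\epsilon_2)\,\ell_n+\cosh(n\epsilon_1-n\epsilon_2)\,\bar\ell_n$$
are regular. Hence $\sinh(n\epsilon_1)\sinh(n\epsilon_2)\ell_n$ is regular, and so is $\epsilon_1\epsilon_2\ell_n$. By the symmetries,
$$\epsilon_1\epsilon_2\log Z(q;\epsilon_1,\epsilon_2)=F_0+\epsilon_1\epsilon_2F_1+(\epsilon_1+\epsilon_2)^2F_2+O(\epsilon^4)$$
for some series $F_i(q)$. Now (2) is a localisation sum on $\Sigma$ itself, and its nonequivariant limit gives
$$\log H_{\Sigma,L}=\tfrac12L^2F_0''+c_2F_1+c_1^2F_2 .$$
The four Chern numbers of toric pairs span $\mathbb Q^4$, so this holds for every pair. A K3 surface gives $G=24F_1$.

For an abelian surface $\Sigma$, [N1, Proposition 5] states that
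$$L^2\int_{\mathrm{Kum}_{n-1}}\exp\Big(c_1(L_n)+\sum t_kp_k\Big)=2n^2\,[q^n]H_{\Sigma,L}.$$
Replace an ample $L$ by $L^{\otimes m}$ and compare coefficients of $m^2$. This gives $\phi(\mathrm{Kum}_{n-1})=n^4[q^n]F_0$, so $F_0=F$. ∎

## 3. Stable maps to the line

### 3.1. The twisted theory

Let $\omega\in H^2(\mathbb P^1)$ be the point class. Write $\langle\cdots\rangle_{g,d}$ for connected descendent invariants of $\mathbb P^1$, with $\Theta$ inserted in the integrand.

The class $\mathbb V$ is compatible with pullback under forgetting markings. On a boundary divisor it differs from the corresponding class for the normalised curve by the fibre of $[\mathcal O(1)]-[\mathcal O]$ at the node. Since
$$\mathrm{ch}\big([\mathcal O(1)]-[\mathcal O]\big)=\omega,$$
this difference does not affect any $\mathrm{ch}_{2k}$. So $\Theta$ is compatible with both forgetting and gluing.

It follows that the twisted invariants satisfy the string and divisor equations, and the splitting axioms with the ordinary Poincaré pairing. They therefore also satisfy the genus 0 topological recursion relation and Getzler's relation.

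The Grothendieck–Riemann–Roch formula for stable maps ([CG], extending [FP]) gives, against the virtual class,
$$\frac{\mathsf p_k}{(2k)!}=\pi_*\big(\psi_{m+1}^{2k}\mathrm{ev}_{m+1}^*\omega\big)-\sum_{i=1}^m\psi_i^{2k-1}\mathrm{ev}_i^*\omega+\frac12\iota_*\Big(\mathrm{ev}^*\omega\sum_{a+b=2k-2}(-1)^a\psi_+^a\psi_-^b\Big).$$
Here $\iota$ is the map from the space of stable maps with a chosen node and an ordering of its two branches. Put
$$\mathcal Z=\exp\sum_{g,d\ge0}\hbar^{2g-2}q^d\Big\langle\exp\sum_{a\ge0}w_a\tau_a(\omega)\Big\rangle_{g,d}.$$
Every marking carries $\omega$, so the middle term of the formula contributes zero. At a node, the product of $\omega$ with the diagonal class is $\omega\otimes\omega$. Therefore
$$\partial_k\mathcal Z=(2k)!\Big(\frac{\partial}{\partial w_{2k}}+\frac{\hbar^2}2\sum_{a+b=2k-2}(-1)^a\frac{\partial^2}{\partial w_a\partial w_b}\Big)\mathcal Z. \tag{3}$$
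There are no unstable corrections, because an insertion $\tau_{2k}(\omega)$ integrates to zero for $(g,m,d)=(0,3,0)$ and $(1,1,0)$, by dimension.

### 3.2. Proof of Theorem 4

For a partition $\lambda$ let $V(s)=\sum_{(i,j)\in\lambda}e^{s(j-i)}$, and let $\varsigma=2\sinh(s/2)$. Define numbers $\mathsf e_a(\lambda)$ by
$$\mathsf e(s)=\sum_{i\ge1}e^{s(\lambda_i-i+1/2)}=\frac1\varsigma+\varsigma V(s)=\frac1s+\sum_{a\ge0}\mathsf e_a(\lambda)s^{a+1}.$$
The Gromov–Witten/Hurwitz correspondence for $\mathbb P^1$ [OP], combined with the hook length formula, says that
$$\mathcal Z|_{t=0}=\sum_\lambda\frac{q^{|\lambda|}}{\prod_\square(\hbar h(\square))^2}\exp\sum_aw_a\hbar^a\mathsf e_a(\lambda).$$
Each summand is an eigenvector of the operator on the right of (3). Its eigenvalue is
$$(2k)!\,\hbar^{2k}\,[s^{2k}]\big(-\tfrac12\mathsf e(s)\mathsf e(-s)\big).$$

The two standard expressions for the tangent character of the Hilbert scheme of $\mathbb C^2$, at $\epsilon_1=-\epsilon_2=s$, give
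$$\sum_\square2\cosh(sh(\square))=V(s)+V(-s)+\varsigma^2V(s)V(-s)=-\mathsf e(s)\mathsf e(-s)-\varsigma^{-2}.$$
So the eigenvalue is $\sum_\square(\hbar h(\square))^{2k}$ plus a constant independent of $\lambda$. Solving (3), we find that $\mathcal Z|_{w=0}$ equals $Z$ times a factor independent of $q$. Hence
$$\log Z=\sum_{g\ge0,\ d\ge1}\hbar^{2g-2}q^d\langle\ \rangle_{g,d}.$$
Comparison with Proposition 5 proves the theorem. ∎

### 3.3. Genus zero

Define $\Psi(s)=\sum_{k\ge0}\Psi_ks^{2k}$ by $\Psi_0=1$ and $\Psi_{k+1}=D^{-2}(Y\Psi_k)$. Then $\Psi_1=S$, $\Psi_k=q^k/k!^2+O(q^{k+1})$, and
$$\Psi''(s)=s^2Y\Psi(s). \tag{4}$$
Put $R=\Psi(u)^2=\sum_k R_ku^{2k}$. Equation (4) implies
$$R'''=u^2(4YR'+2Y'R). \tag{5}$$

**Proposition 6.** $\partial_kF=\tfrac12(2k)!\,R_{k+1}$ *for all $k\ge1$.*

*Proof.* Let $\alpha_j=\sum_{d\ge1}q^d\langle\tau_j(\omega)\rangle_{0,d}$ and $\alpha_{-1}=0$. Theorem 4 and the divisor equation give $\alpha_0=S$. Summed over degrees, the topological recursion relation reads
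$$\langle\tau_{j+1}(\omega),\omega,\omega\rangle_0=\langle\tau_j(\omega),1\rangle_0\langle\omega,\omega,\omega\rangle_0+\langle\tau_j(\omega),\omega\rangle_0\langle1,\omega,\omega\rangle_0 .$$
The last factor vanishes. By the string and divisor equations, the relation becomes $\alpha_{j+1}''=Y\alpha_{j-1}$. Thus $\alpha_j=0$ for odd $j$, and $\alpha_{2j}=\Psi_{j+1}$. The genus 0 part of (3) at $w=0$ is now
$$\partial_kF=(2k)!\Big(\Psi_{k+1}+\frac12\sum_{i=1}^{k}\Psi_i\Psi_{k+1-i}\Big)=\frac{(2k)!}{2}R_{k+1}.\qquad∎$$

### 3.4. Genus one: proof of Theorem 3

Use coordinates $x\cdot1+T\omega$ on $H^*(\mathbb P^1)$, and set $q=e^T$. The primary degree 0 invariants of genus 0 and 1 reduce to those with three markings and one marking, respectively. For dimension reasons $\Theta$ does not change these. By Theorem 4, the primary potentials in genus 0 and 1 are therefore
$$\mathcal F=\tfrac12x^2T+F,\qquad \mathcal G=-\frac{T}{24}+\frac{G}{24}=\frac{\Lambda}{24}.$$

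Let $c^\mu_{\alpha\beta\cdots}$ denote derivatives of $\mathcal F$ with one index raised by the Poincaré pairing. Getzler's relation [Ge], in the form given in [DZ] and with all four external indices equal to $T$, is
$$\begin{aligned}0={}&3c^\mu_{TT}c^\nu_{TT}\mathcal G_{\mu\nu}-4c^\mu_{TT}c^\nu_{T\mu}\mathcal G_{T\nu}-c^\mu_{TT}c^\nu_{TT\mu}\mathcal G_\nu+2c^\mu_{TTT}c^\nu_{T\mu}\mathcal G_\nu\\&+\tfrac16c^\mu_{TTT}c^\nu_{T\mu\nu}+\tfrac1{24}c^\mu_{TTTT}c^\nu_{\mu\nu}-\tfrac14c^\mu_{TT\nu}c^\nu_{TT\mu}.\end{aligned}$$
Here $c^x_{TT}=Y$, $c^T_{TT}=0$ and $c^\nu_{x\mu}=\delta^\nu_\mu$. The seven terms are, in order,
$$0,\quad -4Y\mathcal G'',\quad 0,\quad 2Y'\mathcal G',\quad 0,\quad Y''/12,\quad 0.$$
Thus
$$Y''-2Y\Lambda''+Y'\Lambda'=0, \tag{6}$$
which is Theorem 3. ∎

## 4. Proof of Theorem 1

We integrate the equations of §3 by the classical method of Darboux transformations.

Define $z=q+O(q^2)$ by $2\sqrt z=D^{-1}\sqrt Y$, so that $z'^2=zY$. Proposition 6 and (5) give
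$$\partial_kY=(2k)!\,(2YR_k'+Y'R_k),\qquad\text{that is,}\qquad \partial_k\sqrt Y=(2k)!\,(R_k\sqrt Y)'.$$
Hence $\partial_kz=(2k)!R_kz'$. The derivative with respect to $t_k$ *at fixed $z$* is therefore
$$\delta_k=\partial_k-(2k)!\,R_kD.$$
Put $\delta=\sum_{k\ge1}u^{2k}\delta_k/(2k)!$. For any series $g$ we have
$$\delta(g')=(\delta g)'+R'g',\qquad \delta Y=2R'Y,\qquad \delta\log q=1-R. \tag{7}$$

Introduce
$$\mathcal A(s,r)=D^{-1}\big(\Psi''(s)\Psi(r)\big),\qquad \mathcal B(s,r)=D^{-1}\big(\Psi'(s)\Psi'(r)\big).$$
The product rule and (4) give
$$\mathcal A(s,r)+\mathcal B(s,r)=\Psi'(s)\Psi(r),\qquad r^2\mathcal A(s,r)=s^2\mathcal A(r,s). \tag{8}$$

**Lemma 7.** *The following identities hold:*
$$\delta\Psi(s)=-\mathcal B(s,u)\Psi(u),\qquad \delta\mathcal B(s,r)=-\mathcal B(s,u)\mathcal B(u,r),\qquad \delta\mathcal A(s,r)=\mathcal A(s,u)\mathcal A(u,r),$$
$$\delta\Lambda=14\,\mathcal A(u,u)-10\,\mathcal B(u,u).$$

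*Proof.* Put $\xi=\delta\Psi(s)$ and $\eta=\delta(\Psi'(s))$. By (4) and (7),
$$\eta=\xi'+R'\Psi'(s),\qquad \eta'=s^2Y\big(\xi+R'\Psi(s)\big).$$
Since $Y=O(q)$, this system has at most one solution without constant terms in $q$. We check that
$$\xi=-\mathcal B(s,u)\Psi(u),\qquad \eta=\mathcal A(s,u)\Psi'(u)$$
is a solution. The first equation follows from (8) and $R'=2\Psi(u)\Psi'(u)$. For the second, (4) and (8) give
$$\eta'=s^2Y\Psi(u)\big(\Psi(s)\Psi'(u)+\mathcal A(u,s)\big)=s^2Y\Psi(u)\big(2\Psi(s)\Psi'(u)-\mathcal B(s,u)\big),$$
as required.

We can also write $\eta=\frac12R'\Psi'(s)-\mathcal B(s,u)\Psi'(u)$. Consequently
$$(\delta\mathcal B(s,r))'=\delta\big(\Psi'(s)\Psi'(r)\big)-R'\Psi'(s)\Psi'(r)=-\big(\mathcal B(s,u)\mathcal B(u,r)\big)',$$
which proves the second identity. Applying $\delta$ to the first equation in (8) gives the third:
$$\delta\mathcal A(s,r)=\mathcal A(s,u)\Psi'(u)\Psi(r)-\big(\Psi'(s)\Psi(u)-\mathcal B(s,u)\big)\mathcal B(u,r)=\mathcal A(s,u)\mathcal A(u,r).$$

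Finally let $\zeta=\delta\Lambda=\delta G+R-1$, a series without constant term. From (7),
$$\delta(Y')=2R''Y+3R'Y',\qquad \delta(Y'')=2R'''Y+5R''Y'+4R'Y'',$$
$$\delta(\Lambda')=\zeta'+R'\Lambda',\qquad \delta(\Lambda'')=\zeta''+R''\Lambda'+2R'\Lambda''.$$
Apply $\delta$ to (6) and subtract $4R'$ times (6). The result is
$$2Y\zeta''-Y'\zeta'=2YR'''+5Y'R''.$$
The operator $g\mapsto2Yg'-Y'g$ is injective on power series, because it sends $q^m$ to $(2m-1)q^{m+1}+\cdots$. By (5), the unique solution is
$$\zeta'=24u^2YR-5R''=14\,\Psi(u)\Psi''(u)-10\,\Psi'(u)^2. \tag{9}$$
Applying $D^{-1}$ finishes the proof. ∎

Now regard $\Psi$ as the column vector $(\Psi_k)$, and regard $\mathcal A,\mathcal B$ as the matrices of their coefficients of $s^{2k}r^{2l}$. Put $C_k=\partial C/\partial t_k$. Lemma 7 and (7) become
$$\delta_k\Psi=-\mathcal BC_k\Psi,\qquad \delta_k\mathcal B=-\mathcal BC_k\mathcal B,\qquad \delta_k\mathcal A=\mathcal AC_k\mathcal A,\qquad \delta_k\log q=-\Psi^{\mathsf T}C_k\Psi .$$
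At $t=0$ we have $Y=q=z$ and $H=1$, so $\Psi=v$, $\mathcal A=A$ and $\mathcal B=B$. The system determines all $t$-derivatives at $t=0$, so it has only one solution with these initial values. Direct differentiation shows that this solution is
$$\Psi=(1+BC)^{-1}v,\qquad \mathcal B=(1+BC)^{-1}B,\qquad \mathcal A=(1-AC)^{-1}A,\qquad q=ze^{-W}.$$
For the last formula, use the symmetry of $B$ and $C$ together with
$$\delta_k\big(C(1+BC)^{-1}\big)=(1+CB)^{-1}C_k(1+BC)^{-1}.$$

Next, $\delta_k\log\Delta_+=\operatorname{tr}(\mathcal BC_k)$ and $\delta_k\log\Delta_-=-\operatorname{tr}(\mathcal AC_k)$. In other words,
$$\delta\log\Delta_+=\mathcal B(u,u),\qquad \delta\log\Delta_-=-\mathcal A(u,u).$$
By (7) and (8), $\delta\log Y=4\mathcal A(u,u)+4\mathcal B(u,u)$. Lemma 7 gives $\delta\Lambda$. Integrating from $t=0$, and then using $z'^2=zY$, we obtain
$$Y=z\,\frac{\Delta_+^4}{\Delta_-^4},\qquad H=\frac qz\,\Delta_+^{-10}\Delta_-^{-14},\qquad \frac{dq}q=\frac{\Delta_-^2}{\Delta_+^2}\,\frac{dz}z. \tag{10}$$
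Theorem 1 follows by substituting $q=ze^{-W}$ in the residues
$$\phi(K3^{[n]})=\operatorname{Res}Hq^{-n}\frac{dq}q,\qquad \phi(\mathrm{Kum}_n)=(n+1)\operatorname{Res}Yq^{-n-1}\frac{dq}q.\qquad∎$$

**Comparison with [Ob].** Oberdieck's $t_{2k}$, $q$ and $Q$ are our $(-1)^k(2k)!\,t_k/2$, $-z$ and $q$. Expanding the geometric series and the logarithms shows that his multiple sums $L$ and $M$ are $-\frac12W$ and $-\frac12\log(\Delta_+\Delta_-)$. His conjecture thus reads
$$H=(q/z)^2\,(dz/dq)\,(\Delta_+\Delta_-)^{-12},\qquad q=ze^{-W},$$
and this follows from (10).

## 5. Proof of Theorem 2

Write $S=\sum S_nq^n$ and $G=\sum G_nq^n$; note that $S_1=1$. Let $\mathcal N\subset\mathbb Q[t]$ consist of the polynomials in the $S_n$ and $G_n$ with nonnegative rational coefficients. Write $x\le y$ if $y-x\in\mathcal N$, and extend this to series coefficient by coefficient. This relation is preserved by sums, by multiplication by series $\geq0$, and by $D^{\pm1}$. In particular $\Psi_k\ge0$, $R_k\ge0$ and $H\ge0$.

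Let $\chi:\mathbb Q[t]\to\mathbb Q$ be the specialisation $t_k=(-1)^{k-1}/k$. By (1), for any polynomial $Q$,
$$\int_Xc(T_X)\,Q(p_1,p_2,\dots)=\chi\big(Q(\partial_1,\partial_2,\dots)\,\phi(X)\big). \tag{11}$$
The known Euler characteristics [GS] give $\chi(S_n)=\sigma(n)$ and $\chi(G_n)=24\sigma(n)/n$, where $\sigma(n)$ is the sum of the divisors of $n$. So $\chi$ is nonnegative on $\mathcal N$.

### Step 1. Each $\partial_k$ preserves $\mathcal N$

Put $E=\zeta-(R-1)=\sum_{k\geq1} E_ku^{2k}$, so that $E=\delta G$. By Proposition 6 and the definition of $\delta_k$,
$$\partial_kS=\tfrac12(2k)!\,R_{k+1}',\qquad \partial_kG=(2k)!\,(R_kG'+E_k). \tag{12}$$
Expand $\Psi(u)=\sum_{a\ge0}\Psi_{[a]}q^a$. Then (9) gives
$$E'=\sum_{a,b\ge0}\big((a+b)^2-(a+b)+6(a-b)^2\big)\Psi_{[a]}\Psi_{[b]}\,q^{a+b}.$$
The coefficient in parentheses lies between $\frac12(a+b)^2$ and $7(a+b)^2$. Therefore
$$\tfrac12R_k'\le E_k\le7R_k'. \tag{13}$$
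By (12) and (13), the derivation $\partial_k$ sends the generators of $\mathcal N$ into $\mathcal N$. So it preserves $\mathcal N$.

### Step 2. The operator corresponding to $c_4$ preserves $\mathcal N$

This operator is $\mathsf c=\frac12(\partial_1^2-\partial_2)$. Since $\mathsf c(xy)=\mathsf c(x)y+\partial_1x\,\partial_1y+x\,\mathsf c(y)$, it suffices to show that $\mathsf cF\ge0$ and $\mathsf cG\ge0$.

For a symmetric function $\kappa$, say that the series $\frac1{m!}\sum\kappa(a_1,\dots,a_m)S_{a_1}\cdots S_{a_m}q^N$ has *kernel* $\kappa$. Here $a_i\geq1$ and $N=\sum a_i$. The series $R_2=S^2+2D^{-2}(SS'')$ has kernel
$$\rho(a,b)=2+2\theta\in[3,4],\qquad \theta=\frac{a^2+b^2}{(a+b)^2}.$$

For three indices, put $x_i=a_i/N$ and let $\rho_i$ be $\rho$ evaluated at the other two indices. Put $y=\sum x_i^2(2-x_i)$, so that $y<1$. By Proposition 6 and (5), the kernels of $\partial_1^2F$ and $\partial_2F$ are, respectively,
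$$4N\sum_i\rho_i(1-x_i)(1-x_i+x_i^2)\ge12N(1+y),\qquad 24\sum_i\rho_ix_i^2(2-x_i)\le96y .$$
The first is strictly larger when $N\ge4$. When $N=3$ the two values are $56$ and $40$. Thus $\mathsf cF$ has a strictly positive kernel.

By (9), $E_1=14S'-2S$ and $E_2=48D^{-1}(SS'')-5R_2'-R_2$. Substituting in (12) gives
$$2\,\mathsf cG=16S^2(G''-G')+U_1G'+U_0,$$
where
$$\begin{aligned}U_1&=16S^2+16SS'+4R_2'-24R_2,\\ U_0&=112SS''-16SS'+28R_2''+116R_2'+24R_2-1152D^{-1}(SS'').\end{aligned}$$
The kernel of $U_1$ is $32+16N+(4N-24)\rho$. It equals $16$ for $N=2$, is at least $32(N-2)$ for $3\le N\le6$, and is clearly positive for $N>6$. The kernel of $U_0$ is
$$(1-\theta)(56N^2+216N+48)+32\,\theta\,(N-3)(7N-1).$$
It is positive for $N\ge3$, and equals $144$ for $N=2$, where $\theta=\frac12$. Since $G''\ge G'$, we conclude that $\mathsf cG\ge0$.

### Step 3. Strict positivity when $l=0$

In the Kummer case put $X_m=S_{m+1}$. In the Hilbert scheme case put $X_m=G_m$ for $m\ge1$, and $X_0=1$. In both cases $\phi(X)\ge X_n$, and $\chi(X_m)>0$ for all $m$.

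We have $R_k\ge\Psi_k\ge q^k/k!^2$ and $R_{k+1}\ge\Psi_kS$. So (12) and (13) give, for $m\ge k$,
$$\partial_kX_m\ge\varepsilon X_{m-k}$$
with a rational $\varepsilon>0$ depending on $m$ and $k$. The strictly positive kernels in Step 2, with two indices equal to $1$, similarly give $\mathsf cX_m\ge\varepsilon X_{m-2}$ for $m\geq2$. Iterating, we obtain
$$\mathsf c^b\partial_{k_1}\cdots\partial_{k_r}\phi(X)\ge\varepsilon X_j,\qquad j=n-2b-\sum k_i,$$
for some $\varepsilon>0$. By (11), this proves (b) for $l=0$. Part (a) is the case $j=b=0$.

### Step 4. The remaining Chern classes

Induction gives $\Psi_k\le S^k/k!$, because $D^2(S^k/k!)\ge YS^{k-1}/(k-1)!$. Hence $R_k\le(2S)^k/k!$. Also $R_2\ge\frac32S^2$, so $\partial_1S\ge3SS'$.

Let $U$ be either $S'$ or $H$. By (12), (13) and the formula for $E_1$,
$$\partial_kU\le7\cdot\frac{2^k(2k)!}{k!}\,(S^kU)',\qquad \partial_1U\ge3(SU)'.$$
It follows that $\partial_1(S^iU)\ge3(S^{i+1}U)'$, and so $\partial_1^kU\ge3^kD^k(S^kU)$. Now $\phi(X)$ is a positive multiple of the coefficient of $q^{n+1}$ in $S'$, or of $q^n$ in $H$. Therefore
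$$\partial_k\phi(X)\le\gamma_kn^{1-k}\,\partial_1^k\phi(X),\qquad \gamma_k=7\Big(\frac23\Big)^k\frac{(2k)!}{k!}. \tag{14}$$

Put $K=\sum m_i$ and $I(Q)=\int_Xc_{2j}c_4^bp_{k_1}\cdots p_{k_r}Q$. By Step 3, $I(p_1^K)>0$. All our operators commute and preserve $\mathcal N$, so we may apply (14) to one factor at a time. For every partition $\nu$ of $K$ this gives the numerical inequalities
$$0\le I\Big(\prod_ip_{\nu_i}\Big)\le I(p_1^K)\prod_{\nu_i\ge2}\gamma_{\nu_i}n^{1-\nu_i}.$$

By (1), $m!\,c_{2m}$ is the sum, over all permutations of $m$ letters, of the sign times the product of $p_k$ over the cycle lengths $k$. There are $m(m-1)\cdots(m-k+1)/k$ possible cycles of length $k$. Put
$$T_k(m)=\frac{m(m-1)\cdots(m-k+1)}k\,\gamma_kn^{1-k}.$$
Bound the contribution of each nonidentity tuple of permutations in absolute value, and drop the condition that its cycles be disjoint. We get
$$\Big(\prod_i m_i!\Big)\, I\Big(\prod_ic_{2m_i}\Big)\ \ge\ I(p_1^K)\Big(2-\exp\sum_i\sum_{k=2}^{m_i}T_k(m_i)\Big).$$
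Here $T_2(m)\le56m^2/(3n)$. For $2\le k<m$ and $30m^2\le n$ we have
$$\frac{T_{k+1}(m)}{T_k(m)}\le\frac{8k(m-k)}{3n}\le\frac{2m^2}{3n}\le\frac1{45}.$$
Since $30\sum m_i^2\le n$, the double sum is at most $\frac{56}{90}\cdot\frac{45}{44}=\frac7{11}<\log2$. This proves (b). ∎

**Remark.** It was observed in [N1], for $n\le8$, that all Chern numbers of $\mathrm{Kum}_{n-1}$ are divisible by $n^3$. This holds for every $n$, for a simple reason. Let $\Sigma$ be an abelian surface, and let $\gamma\in H^4(\Sigma^{[n]},\mathbb Z)$ be the class of subschemes through a fixed point. Under the étale cover $\Sigma\times\mathrm{Kum}_{n-1}\to\Sigma^{[n]}$ of degree $n^4$, the pullback of $\gamma$ has degree $n$ on each copy of $\Sigma$. Hence $\int_{\mathrm{Kum}_{n-1}}c_\lambda=n^3\int_{\Sigma^{[n]}}\gamma\,c_\lambda$ for every Chern monomial $c_\lambda$ of complex degree $2n-2$.
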